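\documentclass[aps,prl,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Iv}{I_{\rm var}}
\newcommand{\HS}{{\rm HS}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Statistical Mechanics of Learning: An Exact Variational Formula for Arbitrary Priors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a variational replica formula with input dependent order
parameters gives the averaged free energy of Bayesian learning, when the
teacher is drawn from the prior and the dimension of the model is at most
proportional to the number of examples. The prior is arbitrary, provided that
it may be split into components at a negligible cost in information. The inputs
must obey a single fourth moment condition, which cannot be dropped. As an
application, we show that predictive distributions in regression become
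Gaussian whatever the prior.
\end{abstract}
\maketitle

Many of the learning curves which statistical physics predicted for idealized
data \cite{Eng} have by now become theorems. For Bayesian learning, the replica
formula has been proved for independent weights and independent input
components \cite{RP,BKMMZ}, for certain generative priors \cite{Gab}, and for
rotationally invariant matrix priors with inputs that satisfy a uniform central
limit theorem \cite{XMZK}. For convex risk minimization, non Gaussian inputs
have been treated under concentration assumptions such as a Poincar\'e
inequality \cite{YLTL,ZLTL}. All these proofs rely on a special structure of
the model and of the data. A theory intended for general data was proposed by
Malzahn and Opper \cite{MO}, who let the order parameters of a trial
Hamiltonian depend on the input. Their approximation is uncontrolled and is
confined to Gaussian priors. They left its accuracy and its extension to other
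priors as open problems.

In this Letter, we solve both problems for outputs that are generated by the
model itself. We show that a local trial Hamiltonian becomes exact as soon as
one fourth moment of the input distribution is small. The prior need not be
Gaussian, factorized, log-concave or symmetric, and the inputs need not have
independent components, concentrated lengths or Gaussian projections. The
derivation is rigorous and uses no replicas. It borrows the Hamilton--Jacobi
view of interpolation \cite{HJ,ZLTL}, the link between differentiability and
self-averaging \cite{CI}, and the idea of simplifying a measure by revealing a
little information \cite{Pin}. The new ingredients are a central limit theorem
for arbitrary measures, and a proof that an entire order parameter field is
self-averaging. The former differs from theorems of Sudakov type \cite{Sud} in
that the directions are drawn from a general distribution.

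We consider a function $f$ drawn from a prior $\mu$. The data $D$ are pairs
$(x_i,y_i)$ with independent inputs from a distribution $p$, and outputs with
density $e^{-h(f(x_i),y_i)}$. We call the likelihood {\em regular} if this
density refers to a probability measure on the outputs and
$|h|,|\partial_fh|\le B$. A regular $h$ may also depend on $x$. Classification
with a smooth link and some label noise is an example. We treat regular
likelihoods, and also Gaussian noise of unit variance, for which we put $B=1$.
As in \cite{MO}, the ensemble is grand canonical: the number of examples is
Poisson with mean $m$. With $Z=\int d\mu[f']\,e^{-\sum_ih(f'(x_i),y_i)}$, the
averaged free energy is
\begin{equation}
F=-\E\ln Z=I+m\,\E h,\qquad I=I(f;D),
\end{equation}
where $\E$ averages over everything that is random. It remains to compute the
mutual information $I$.

We abbreviate $\int g=m\int p(dx)\,g(x)$ and $\|g\|^2=\int|g|^2$. All operators
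refer to this integral. The prior lives on a linear space $\V$ of functions,
of dimension $d$. The projection onto $\V$ has the kernel
$\Pi(x,x')=\sum_{k\le d}\phi_k(x)\phi_k(x')$, where the $\phi_k$ are
orthonormal. Hence $\int\Pi(x,x)=\iint\Pi^2=d$. We let $m\to\infty$ with fixed
constants $B$ and $\kappa$, and assume
\begin{equation}\label{ass}
d\le\kappa m,\qquad \E\|f\|^2\le\kappa m,\qquad
\eps\doteq\frac1m\iint\Pi(x,x')^4\to0 .
\end{equation}
Otherwise the input space, $p$, $\V$ and $\mu$ may vary with $m$ in any way.
The second condition only bounds the mean square of $f(x)$.

The third condition is mild. For linear functions of centered Gaussian inputs
with any covariance, $\eps=3d(d+2)/m^3$. Giving each input an independent
random scale with finite fourth moment changes this by a constant factor. For
inputs with only $\ell$ nonzero components, of random sign and position,
$\eps\le3d^2/m^3+(d/m)^3/\ell^2$, so that any growth of $\ell$ suffices. For
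the polynomials of degree at most $r$ in Gaussian inputs, hypercontractivity
\cite{Jan} gives $\eps\le81^rd^2/m^3$. This last case contains all neural
networks which compute such polynomials, with any width, depth and
distribution of weights.

Our trial model observes $f$ in white noise $\xi$ with a local precision
$u(x)\ge0$, that is, $Y_u=uf+\sqrt u\,\xi$. Its posterior is the prior weighted
by $e^{-H_0}$, with the local Hamiltonian
$H_0[f']=\int(\frac12uf'^2-Y_uf')$. Let $R(x)$ and $K(x)$ be the prior mean and
variance of $f(x)$. For $0\le g\le K(x)$, draw
$a\sim N(R(x),K(x)-g)$ and $\varphi\sim N(a,g)$, and generate an output $y$
from $\varphi$. We define
\begin{equation}
\Psi_x(g)=I(\varphi;y\,|\,a),\qquad
L_x(u)=\max_{0\le g\le K(x)}\Big[\Psi_x(g)-\frac{ug}2\Big],
\end{equation}
and the variational information
\begin{equation}\label{var}
\Iv[\mu]=\inf_{u(\cdot)\ge0}\Big\{I(f;Y_u)+\int L_x(u(x))\Big\}.
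\end{equation}
For a centered Gaussian prior with covariance operator $\mathsf K$, we have
$I(f;Y_u)=\frac12\ln\det(1+\mathsf Ku)$. The stationarity conditions are then
$G=(\mathsf K^{-1}+u)^{-1}$ and $u(x)=2\Psi_x'(G(x,x))$, which are the order
parameter equations of \cite{MO} for a matched teacher.

The function $\Psi$ is concave with $0\le\Psi'\le B^2/2$ (compare
\cite{BKMMZ}). For Gaussian noise this is clear from
$\Psi(g)=\frac12\ln(1+g)$. For a regular likelihood, let $a_q$ be a Brownian
motion started at $R$, and let $P_q(y)$ be the likelihood averaged over
$N(a_q,K-q)$. Both $P_q$ and its derivative $P_q'$ with respect to $a_q$ are
martingales, and $|P_q'|\le BP_q$. By It\^o's formula, $2\Psi'(K-q)$ is the
mean of $P_q'^2/P_q$ integrated over $y$. This increases with $q$ because
$z'^2/z$ is jointly convex. If we continue $\Psi$ as a constant for $g>K$, we
therefore have
\begin{equation}\label{dual}
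\Psi(g)=\min_{0\le u\le B^2}\Big[\frac{ug}2+L(u)\Big]\qquad(g\ge0).
\end{equation}
The function $L$ is convex and vanishes for $u\ge B^2$, so that we may always
take $u\le B^2$. For regular likelihoods, $0\le L\le B$, and $L$ is continuous
in $(R,K)$, uniformly in $u\le B^2$.

A single field $u$ cannot be expected to serve a prior which mixes, for
example, two different signal strengths. We therefore introduce {\em labels}.
A label is a finite valued random variable $J$, jointly distributed with $f$.
It decomposes the prior as $\mu=\sum_j\pi_j\mu_j$, and we call it {\em cheap}
if $I(J;f)=o(m)$. We call the prior {\em concentrated} if every cheap label
satisfies $\sum_j\pi_jW_2(\mu_j,\mu)^2=o(m)$, where $W_2$ is the transport
distance for $\|\cdot\|$. By the inequalities of Talagrand and Marton
\cite{TM}, this holds for Gaussian priors with bounded covariance operator. It
also holds whenever $f$ is a function, with bounded Lipschitz constant, of
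$O(m)$ independent weights that are standard Gaussian or uniformly bounded. Our
main result consists of two statements, both under the assumptions (\ref{ass}).

(A) {\em Every sequence of priors has a subsequence with cheap labels $J$ such
that}
\begin{equation}\label{main}
I=\sum_j\pi_j\,\Iv[\mu_j]+o(m).
\end{equation}
{\em Equation (\ref{main}) remains true for every cheap refinement of $J$.}

(B) {\em For concentrated priors, $I=\Iv[\mu]+o(m)$.}

Thus all sufficiently fine cheap decompositions give the same, correct answer.
Since $I$ is concave in the sample size, its derivative, the learning curve for
the excess logarithmic loss, is determined as well wherever the limit is
differentiable.

To prove these statements we need some notation. For any information $S$ about
$f$, let $a_S(x)$ and $G_S(x)$ be the conditional mean and variance of $f(x)$.
The symbol $\simeq$ means that a difference tends to zero in probability, with
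$x$ drawn from $p$. By (\ref{ass}), $f(x)$, $a_S(x)$, $G_S(x)$ and $\Pi(x,x)$
are bounded in probability. A further random variable $J$, not necessarily
finite valued, is {\em cheap given $S$} if $I(J;f|S)=o(m)$. We call $S$
{\em stable} if every such $J$ satisfies
\begin{equation}\label{stable}
\E\|a_{S,J}-a_S\|^2=o(m),\qquad G_{S,J}\simeq G_S .
\end{equation}
By the chain rule, $(S,J)$ is then stable too. We write $D_t$ for data with
mean size $tm$, and use the standard identities \cite{GSV,LP}
\begin{equation}\label{deriv}
\partial_tI(f;D_t,Y_v|J)=\int I(f(x);y|S),\qquad
\frac{\delta I(f;D_t,Y_v|J)}{\delta v(x)}=\frac12\E G_S(x),
\end{equation}
where $S=(J,D_t,Y_v)$ and $y$ is a fresh output at $x$. The first expression
decreases with $t$.

We begin with a counting property. {\em The complex functions $c(x)$ with
$|c|\le1$ can be sorted into $N$ cells, with $\ln N=o(m)$, such that}
\begin{equation}\label{cells}
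\|\Pi(c-c')\Pi\|_\HS^2=o(m)
\end{equation}
{\em uniformly for $c,c'$ in the same cell.} Indeed, the Gram operator of the
map $c\mapsto\Pi c\Pi$ has the kernel $\Pi(x,x')^2$, whose squared
Hilbert--Schmidt norm is $\eps m$. At most $\sqrt\eps\,m$ of its eigenvalues
exceed $\eta=\eps^{1/4}$. Since $\|c\|^2\le m$, all the operators $\Pi c\Pi$
lie within $\sqrt{\eta m}$ of a complex subspace of this dimension. Their norms
are at most $\sqrt d$. Covering a ball in the subspace at the scale
$\sqrt{\eta m}$ gives $\ln N\le2\sqrt\eps\,m\ln(1+2\sqrt{\kappa/\eta})$.

Next, {\em any $S$ can be made stable, along a subsequence, by adding a cheap
finite valued $J$.} Put $\theta(g)=g+\ln(1+g)$. Consider the infimum of
$m^{-1}\E\int\theta(G_{S,J})$ over all $J$ with $I(J;f|S)\le m/k$. By
martingale convergence, finite valued $J$ suffice. We pass to a subsequence on
which these infima converge for every integer $k$. The limits increase with $k$
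to a finite value. Letting $k$ grow slowly with $m$, we find a cheap $J$ which
attains this value asymptotically, and no cheap variable does better. Let $J'$
be cheap given $(S,J)$, and write $G=G_{S,J}$ and $G'=G_{S,J,J'}$. Then
\begin{equation}
o(m)\ge\E\int[\theta(G)-\theta(G')]
=\E\int\theta'(G)\,(a_{S,J,J'}-a_{S,J})^2+\E\int\rho\Big(\frac{1+G'}{1+G}\Big),
\end{equation}
where $\rho(z)=z-1-\ln z\ge0$. As $\theta'\ge1$, both parts of (\ref{stable})
follow.

We can now derive the central limit theorem. {\em If $S$ is stable, then for
every real $\omega$}
\begin{equation}\label{clt}
\chi(\omega)\doteq\E\big[e^{i\omega(f(x)-a_S(x))}\,\big|\,S\big]
\simeq e^{-\omega^2G_S(x)/2}.
\end{equation}
The idea is that a non Gaussian marginal would allow us to improve on the
conditional mean with very little extra information. Put $\psi=f-a_S$, and let
$\mathcal A$ be the set of inputs with $\Pi(x,x)\le M$ and $G_S(x)\le M$, for a
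fixed $M$. Let $b(x)$ be determined by $S$, with $|b|\le1$ and support in
$\mathcal A$. Put $c=be^{i\omega\psi}$, let $J_1$ be the cell of $c$, and put
$\bar c=\E[c|S,J_1]$. By convexity, (\ref{cells}) holds for $c-\bar c$.
Finally, let $X=\psi+\tau\zeta$, where $\zeta$ is an independent Gaussian field
with covariance $\Pi$. We have $I(J_1,X;f|S)\le\ln N+\kappa m/(2\tau^2)$, so
that $(J_1,X)$ is cheap whenever $\tau\to\infty$. We compare
\begin{equation}
U=\Pi[c-i\omega\bar c\psi]\qquad\text{and}\qquad
\hat U=\Pi\big[be^{i\omega X+\omega^2\tau^2\Pi(x,x)/2}-i\omega\bar cX\big].
\end{equation}
Their difference is
\begin{equation}
\hat U-U=\Pi\big[c\,(e^{i\omega\tau\zeta+\omega^2\tau^2\Pi(x,x)/2}-1-i\omega\tau\zeta)\big]
+i\omega\tau\,\Pi[(c-\bar c)\zeta].
\end{equation}
Averaged over $\zeta$, the squared norm of the second term is
$\omega^2\tau^2\|\Pi(c-\bar c)\Pi\|_\HS^2$. That of the first term is
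\begin{equation}
\iint c(x)c(x')^*\,\Pi\,\big(e^{\omega^2\tau^2\Pi}-1-\omega^2\tau^2\Pi\big)
\le C\iint|\Pi|^3\le Cm\sqrt{\kappa\eps},
\end{equation}
where $C$ depends only on $M$ and $\omega\tau$. Here we used $|\Pi|\le M$ on
$\mathcal A\times\mathcal A$ and the Cauchy--Schwarz inequality. If $\tau$
grows slowly enough, $\E\|\hat U-U\|^2=o(m)$. Now $\E\|U\|^2=O(m)$, and
$\hat U$ is a function of $(S,J_1,X)$. Stability therefore gives
\begin{equation}
\E\int\psi U=\E\int(a_{S,J_1,X}-a_S)\,\hat U+o(m)=o(m).
\end{equation}
Since $\psi\in\V$, the left hand side equals
$\E\int\psi c-i\omega\E\int\bar c\psi^2$. In the last term we may replace
$\psi^2$ by $G_{S,J_1}+(a_{S,J_1}-a_S)^2$, and then by $G_S$. The error is
$o(m)$, because $\E[G_{S,J_1}|S]\le G_S$ implies
$\E\int_{\mathcal A}|G_{S,J_1}-G_S|\le2\E\int_{\mathcal A}(G_S-G_{S,J_1})_+$,
and the last integrand is bounded by $M$. We obtain
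$\E\int b\,(\chi'+\omega G_S\chi)=o(m)$. A suitable choice of the phase $b$
turns this into $\E\int_{\mathcal A}|\chi'+\omega G_S\chi|=o(m)$. We integrate
this approximate differential equation from $\chi(0)=1$, using bounded
convergence in $\omega$. Letting $M\to\infty$ proves (\ref{clt}).

Before turning to the free energy, we reduce (A) to regular likelihoods and
bounded priors. It is enough to prove (A) with an additional error $\eta m$,
for each $\eta>0$. The labels for $\eta=1,\frac12,\frac13,\dots$ can be drawn
independently given $f$. A slowly growing number of them then forms a cheap
common refinement along a diagonal subsequence.

For Gaussian noise, we round $y$ to a grid of mesh $r$ on $[-1/r,1/r]$, keeping
two unbounded end intervals. With probability $r$ we replace the result by a
uniformly random interval. The new output $\tilde y$ has a regular likelihood.
The loss $I(\varphi;y|\tilde y)$ tends to zero with $r$, uniformly over all
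laws with $\E\varphi^2\le\kappa$. To see this, note that the randomization
costs $O(r\ln\frac1r)$. On a bounded interval the log-likelihood varies by at
most $r(|y-\varphi|+r)$. The end intervals have total probability $O(r^2)$, and
comparison with the Cauchy density bounds their contribution by
$\E[1_{\rm end}\ln\pi(1+y^2)]+O(r^2\ln\frac1r)=O(r)$. By the chain rule, $m$
times this uniform bound controls the change in $I$. It also controls the
change in $\sum_j\pi_j\Iv[\mu_j]$ for every label, since $\Psi$ changes by at
most $I(\varphi;y|\tilde y)$ with $\varphi\sim N(R,K)$.

For a regular likelihood, both $I$ and $\Iv$ lie in $[0,Bm]$. The event
$\|f\|^2>Mm$ has probability at most $\kappa/M$ and can be recorded in the
label, at the price of an error $O(m/M)$. Enlarging $\kappa$, we may thus
assume that $\|f\|^2\le\kappa m$ always holds.

We now interpolate between the data and the trial model. Choose a cheap stable
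label $J_0$. From here on, $R$, $K$, $\Psi$ and $L$ refer to the prior
conditioned on $J_0$. Let $\lambda\to\infty$ so slowly that $\lambda I(J_0;f)$
and $\lambda\ln N$ are $o(m)$. Fix $0<s<1$, put
$\Lambda(x)=(1+\Pi(x,x))/s^2$, and define
\begin{equation}\label{Phi}
\Phi(t)=\inf_{J,u,v}\Big\{\lambda I(J;f)+I(f;D_t,Y_v|J)
+\E\int\big[\Lambda\,(v-\bar v)^2+(1-t)L(u)\big]\Big\},\qquad
\bar v=2s+(1-t)u .
\end{equation}
The label $J$ refines $J_0$, and the fields $0\le u\le B^2$ and $v\ge s$ may
depend on $J$. Given $f$ and $J$, the data and the noise are generated afresh.
All terms are nonnegative and $\Phi=O(m)$, so that nearly minimizing labels are
cheap.

For fixed $J$ and $u$ the minimum over $v$ is attained, because the information
depends on $v$ only through the matrix $\Pi v\Pi$, which is weakly continuous
in $v$. At this minimum put $S=(J,D_t,Y_v)$ and $\bar G=\E[G_S|J]$. Since
$v\ge s$, the noise $Y_v$ alone yields an estimator of $f$ with error
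covariance at most $\Pi/s$. Hence
\begin{equation}\label{cov}
\E[{\rm Cov}(f|S)\,|\,J]\le\Pi/s,\qquad \bar G(x)\le\Pi(x,x)/s .
\end{equation}
By (\ref{deriv}), the constraint $v\ge s$ is then inactive and
\begin{equation}\label{stat}
v=\bar v-\frac{\bar G}{4\Lambda}\in[\bar v-s/4,\ \bar v].
\end{equation}
Comparing with $v=\bar v$, and using that extra precision $2s$ adds at most
$s\kappa m$ to the information, we find the two end points
\begin{equation}\label{ends}
\Phi(1)=I+O(sm)+o(m),\qquad \Phi(0)=\Phi_*+O(sm),\qquad
\Phi_*=\inf_{J,u}\Big\{\lambda I(J;f)+I(f;Y_u|J)+\E\int L(u)\Big\}.
\end{equation}
For the first one we also used
$I\le I(J;f)+I(f;D|J)$ and the choice $J=J_0$.

The main step is to show that minimality forces self-averaging. Put
$\Delta=1/\lceil m^2\rceil$. Take $J$ and $u$ within $\Delta$ of the infimum
(\ref{Phi}), with the optimal $v$. The value of $t$ may vary with $m$, which
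makes the following estimates uniform in $t$. {\em For every $J'$ that is cheap
given $S$,}
\begin{equation}\label{self}
\E\int|G_{S,J'}-\bar G|=o(m).
\end{equation}
To prove this, fix $0<\delta<1$. From each cell $k$ that contains a function
with values in $[0,1]$, pick one such function $c_k$, and put
$w_k=\delta(1+c_k)$. Let $Y'_k$ be an additional white noise observation with
precision $w_k$. Together with $Y_v$, it is equivalent to $Y_{v+w_k}$. Let
$\iota_k$ be the logarithm of the likelihood of $(D_t,Y_v,Y'_k)$ under the
teacher $f$, divided by the same likelihood averaged over $\mu_J$. Define
$\iota_0$ in the same way without $Y'_k$, and put
$\bar\iota_k=\E[\iota_k|J,f]$.

We may append to $J$ any index $k=k(J,f)$ and replace $v$ by $v+w_k$. This
raises the first term in (\ref{Phi}) by at most $\lambda\ln N$. The second term
becomes at most $\E\bar\iota_k$, since a mutual information is bounded by the
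mean relative entropy to any reference law. By (\ref{stat}), the quadratic term
changes by $-\frac12\int w_k\bar G+\int\Lambda w_k^2$. Near minimality thus
implies
\begin{equation}\label{min}
\E\min_k\Big[\bar\iota_k-\frac12\int w_k\bar G\Big]
\ge\E\iota_0-C_s\delta^2m-o(m),\qquad C_s=4(1+\kappa)/s^2 .
\end{equation}

Given $J$ and $f$, the variable $\iota_k$ is a function of the white noises
with squared Lipschitz constant $O(m)$, because the prior and the precisions
are bounded. Adding one example changes it by at most $2B$. We use two standard
bounds on $\ln\E e^{\beta(T-\E T)}$ for $\beta>0$. It is at most
$\beta^2\ell^2/2$ for an $\ell$-Lipschitz function $T$ of Gaussian noise. It is
at most $m(e^{\beta\ell}-1-\beta\ell)$ for a function of a Poisson sample of
mean size at most $m$ whose increments are bounded by $\ell$ \cite{Wu}. Applied
in turn, they give
$\ln\E[e^{\beta(\bar\iota_k-\iota_k)}|J,f]\le C\beta^2m$ for $\beta\le1$.
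Consequently $\E\max_k(\bar\iota_k-\iota_k)\le C\beta m+\beta^{-1}\ln N$, which
is $o(m)$ for a suitable $\beta\to0$. Therefore (\ref{min}) extends to an
arbitrary random index $k$:
\begin{equation}\label{low}
\E[\iota_k-\iota_0]\ge\frac12\E\int w_k\bar G-C_s\delta^2m-o(m).
\end{equation}

Write $G'=G_{S,J'}$. Let $c$ be the indicator of the set $\{G'<\bar G\}$, let
$k$ be its cell, and put $w=\delta(1+c)$. This index is determined by $(S,J')$.
The difference $\iota_k-\iota_0$ is the log-likelihood ratio of $Y'_k$ under
$f$ against its prediction from $S$. We insert the prediction from $(S,J')$,
which splits the mean of this difference into two parts. One is a relative
entropy between the two predictions. By data processing it is at most
$I(J';f|S)=o(m)$. The other is the information in $Y'_k$ given $(S,J')$, which
is at most its value for a Gaussian with the same covariance
$\Gamma={\rm Cov}(f|S,J')$. Thus
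\begin{equation}\label{up}
\E[\iota_k-\iota_0]\le\frac12\E\ln\det(1+\Gamma\,\Pi w_k\Pi)+o(m)
\le\frac12\E\int wG'+o(m).
\end{equation}
For the second inequality, note that on matrices $A\ge\delta$ the gradient of
$\ln\det(1+\Gamma A)$ lies between $0$ and $1/\delta$. Its Hilbert--Schmidt
norm is at most $\sqrt d/\delta$. By (\ref{cells}) we may therefore replace
$w_k$ by $w$, and then bound the logarithm of the determinant by the trace. By
(\ref{cov}) and (\ref{cells}), the same replacement is allowed in
$\int w_k\bar G$. Combining (\ref{low}) and (\ref{up}) gives
\begin{equation}
\E\int(\bar G-G')+\E\int(\bar G-G')_+\le2C_s\delta m+o(m).
\end{equation}
The first term is nonnegative, since conditioning lowers the mean variance. As
$\delta$ is arbitrary, (\ref{self}) follows.

Taking $J'$ trivial shows that $G_S\simeq\bar G$. Moreover,
$\E\|a_{S,J'}-a_S\|^2=\E\int(\bar G-G')$, so that $S$ is stable. By
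(\ref{clt}), the law of $f(x)$ given $S$ is asymptotically $N(a_S,\bar G)$. The
label $J$ is a cheap refinement of $J_0$ and hence stable as well, so that the
law of $f(x)$ given $J$ is asymptotically $N(R,K)$. Comparing the two
characteristic functions yields
\begin{equation}
\E[e^{i\omega a_S(x)}|J]\simeq e^{i\omega R-\omega^2(K-\bar G)/2}.
\end{equation}
The left hand side has modulus at most one. Hence $(\bar G-K)_+\simeq0$, and
$a_S(x)$ given $J$ is asymptotically $N(R,(K-\bar G)_+)$. This is the joint law
used to define $\Psi$. Now $I(f(x);y|S)$ is the mean entropy of the predictive
law of $y$, minus that of the likelihood. For a regular likelihood, these
entropies are bounded and are Lipschitz with respect to the bounded Lipschitz
distance between laws of $f(x)$. We conclude that
\begin{equation}\label{key}
\int I(f(x);y|S)=\E\int\Psi(\bar G)+o(m).
\end{equation}

It follows that $\Phi$ is almost constant. The second derivatives of
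$I(f;D_t,Y_v|J)$, in $t$ and in bounded directions of $v$, are $O(m^2)$. A step
of size $\Delta$ is thus described by (\ref{deriv}) up to $O(\Delta)$. To move
forward, we keep $J$ and $u$ and replace $v$ by $v-\Delta u$. This leaves
$v-\bar v$ unchanged, and (\ref{key}) and (\ref{dual}) give
\begin{equation}
\Phi(t+\Delta)-\Phi(t)\le\Delta\,\E\int\Big[\Psi(\bar G)-\frac{u\bar G}2-L(u)\Big]
+\Delta\,o(m)\le\Delta\,o(m).
\end{equation}
To move backward, let $u_*(x)$ attain the minimum in (\ref{dual}) for
$g=\bar G(x)$. We replace $v$ by $v+\Delta u_*$ and $u$ by
$[(1-t)u+\Delta u_*]/(1-t+\Delta)$. Again $v-\bar v$ is unchanged, and the
convexity of $L$ gives
\begin{equation}
\Phi(t-\Delta)-\Phi(t)\le\Delta\,\E\int\Big[\frac{u_*\bar G}2+L(u_*)-\Psi(\bar G)\Big]
+\Delta\,o(m)=\Delta\,o(m).
\end{equation}
Summing over the steps, we get $\Phi(1)-\Phi(0)=o(m)$. Since $s$ is arbitrary,
(\ref{ends}) shows that $\Phi_*=I+o(m)$ for every sufficiently slowly growing
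$\lambda$.

We can now complete the proof. For a cheap refinement $J$ of $J_0$, stability
allows us to replace $L$ by the function belonging to $\mu_J$, with an error
$o(m)$. Choosing $\lambda$ so that also $\lambda I(J;f)=o(m)$, we obtain
$\sum_j\pi_j\Iv[\mu_j]\ge I-o(m)$ for every such $J$. A near minimizer of
$\Phi_*$ is cheap and satisfies the opposite inequality. So do its cheap
refinements, since further conditioning lowers $I(f;Y_u|J)$ for the same field
$u$. This proves (A).

For (B), we may again take the likelihood to be regular. The score of a law on
$\mathbb R^d$ convolved with the standard Gaussian has mean square at most $d$.
Differentiating the entropy along an optimal coupling, as in the transport
bounds of \cite{PW}, shows that $I(f;Y_u)$ differs between $\mu_j$ and $\mu$ by
at most $B\sqrt d\,W_2(\mu_j,\mu)$. The same distance bounds the changes of $R$
and $\sqrt K$ in the norm $\|\cdot\|$. For a concentrated prior, the right hand
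side of (\ref{main}) is therefore $\Iv[\mu]+o(m)$. This holds along a
subsequence of every subsequence, which proves (B).

We will illustrate the theory for regression with Gaussian noise. Here the
label can be found by minimization. For a fixed field $u$, put
$S=(D_t,Y_{(1-t)u})$. Since $I(f(x);y|S)\le\frac12\ln(1+\E G_S)$,
Eq.~(\ref{deriv}) gives $\partial_tI(f;S)\le\int L(u)$. Thus $I\le\Iv[\mu]$ for
all priors and inputs. This is the argument known for Gaussian inputs from
\cite{KM}. Together with (A), it yields for {\em every} prior
\begin{equation}
I\le\inf_J\Big\{I(J;f)+\sum_j\pi_j\Iv[\mu_j]\Big\}\le I+o(m),
\end{equation}
where only the second inequality requires (\ref{ass}).

The same interpolation shows that the condition on $\eps$ cannot be dropped.
{\em Suppose that $\Pi(x,x)\le\kappa$. For Gaussian noise and the centered
Gaussian prior with covariance $\Pi$,}
\begin{equation}\label{nec}
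\Iv-I\ge\frac{\eps m}{128(1+\kappa)^6}.
\end{equation}
This prior is concentrated. Hence, when $\Pi(x,x)$ is bounded, (B) holds for
all concentrated priors if and only if $\eps\to0$. To derive (\ref{nec}), note
that raising $u(x)$ to $1/(1+K(x))$ lowers $L$ at the rate $K/2$, and raises
$I(f;Y_u)$ at most at that rate. We may therefore take $1/(1+K)\le u\le1$,
where $L(u)=\rho(u)/2$. Integrating (\ref{deriv}) gives the sum rule
\begin{equation}\label{sum}
I(f;Y_u)+\int L(u)-I=\frac12\int_0^1dt\;\E\int\rho\big(u(1+G_S)\big).
\end{equation}
As $G_S\le\kappa$ and $\rho''(z)=z^{-2}$, we have
$\E\rho\ge{\rm Var}\,G_S(x)/[2(1+\kappa)^4]$. Let $\Gamma$ be the posterior
covariance. An extra example at $x'$ lowers $G_S(x)$ by
$\Gamma(x,x')^2/(1+G_S(x'))$. The variance of a Poisson functional is at least
the integral of its squared mean increment \cite{LP}. With Jensen's inequality,
this gives
\begin{equation}
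\int{\rm Var}\,G_S\ge\frac t{(1+\kappa)^2}\iint\big(\E\Gamma(x,x')\big)^4 .
\end{equation}
The mean posterior precision on $\V$ is $1+t+(1-t)\Pi u\Pi\le2$, so that
$\E\Gamma\ge\frac12$ by operator convexity of the inverse. The double integral
equals $\langle T,(\E\Gamma)^{\otimes4}T\rangle$ with
$T=\int\phi^{\otimes4}$. It is therefore at least $|T|^2/16=\eps m/16$.
Inserting this into (\ref{sum}) proves (\ref{nec}).

As a second application we consider the Gaussian cavity field, which underlies
the relations between training and test quantities in \cite{MO}. For this
statement no label is needed. {\em Assume (\ref{ass}) and Gaussian noise, and
let $t$ be uniform on $[0,1]$. For every prior, the bounded Lipschitz distance
from the posterior law of $f(x)$ given $D_t$ to the set of Gaussian laws tends
to zero in probability.} To see this, put $S=(t,D_t)$, and choose along a
subsequence a cheap $J$ which makes $S$ stable. For additional data $D'$ of
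mean size $\delta m$,
\begin{equation}
\delta\int I(f(x);y|S,J)\ge I(f;D'|S,J)\ge I(f;D'|S)-o(m)
\ge\delta\int I(f(x);y|S)-\frac{\delta^2\kappa m}2-o(m).
\end{equation}
The last step averages over $t$, using that $I(f;D_t)$ is concave with initial
slope at most $\kappa m/2$. As $\delta$ is arbitrary, $\int I(J;y|S)=o(m)$. By
Pinsker's inequality, $J$ does not change the predictive law of $y$
asymptotically. Dividing its characteristic function by $e^{-\omega^2/2}$, we
see that $J$ does not change the law of $f(x)$ either. The claim now follows
from (\ref{clt}). Thus, at most sample sizes, even a discrete or strongly
multimodal prior leads to Gaussian predictions.

The restriction to finite dimension can be relaxed for kernel models. Take a
regular likelihood, and add to $f$ an independent centered Gaussian process
whose kernel satisfies $\iint K_2^2=o(m)$. Let $A$ be its Gram matrix on the
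inputs and $A'$ the diagonal part of $A$. Since
$\|\sqrt A-\sqrt{A'}\|_\HS^2\le{\rm tr}|A-A'|$, the values of the process can
be coupled to independent Gaussians with total mean square distance $o(m)$. The
outputs of the two models then differ in $o(m)$ places on average. Changing one
output changes $\ln Z$ by at most $2B$, and each model minimizes the mean of
$-\ln Z$ for its own data. Hence their free energies agree up to $o(m)$. The
added process is thereby absorbed into a regular, input dependent likelihood,
to which (A) and (B) apply.

Several questions remain open. Our results concern a teacher drawn from the
prior. They do not cover mismatched learning, where replica symmetry may break,
nor noiseless classification and the hard margin formula of \cite{MO}. We have
also made no attempt to obtain a rate of convergence. Finally,
Eq.~(\ref{var}) removes the random examples and the likelihood from the many
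body problem, but it leaves the denoising problem $I(f;Y_u)$ to be solved for
the prior at hand. For wide polynomial networks this is a problem of matrix or
tensor denoising, and any progress on it now translates directly into learning
curves.

\end{document}
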